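\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Gg}{\mathcal{G}}
\newcommand{\Ss}{\mathcal{S}}
\newcommand{\Ww}{\mathcal{W}}
\newcommand{\Zz}{\mathcal{Z}}
\newcommand{\Ds}{\mathsf{D}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Generic Families of Dirac Operators and the Chern Character}
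\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\small ABSTRACT: Eta forms and local index formulas for families are usually obtained by assuming that the kernels have constant dimension, or by adding an operator of finite rank. We determine how the kernels, and the rest of the spectrum, behave in a generic geometric family. Take any fibration whose fibres are spin manifolds of dimension at least three, closed or with boundary. After an arbitrarily small local change of the fibrewise metric, every finite part of the Dirac spectrum varies like a generic family of matrices. The same holds for twisted Dirac operators when the metric is fixed and the connection is varied. This establishes Arnold's transversality hypothesis for Dirac operators. In particular the kernel jumps along submanifolds of explicit codimension. For twisted operators on even-dimensional fibres, the jumping locus determines the Chern character of the index bundle.}

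\section{Introduction}

Consider a fibre bundle $M\to B$ of closed even-dimensional Riemannian spin manifolds, and a Hermitian bundle $E\to M$ with a unitary connection. The twisted Dirac operators of the fibres form a family $\Ds=\{D_b\}_{b\in B}$. If $\dim\Ker D_b$ is independent of $b$, the Bismut superconnection produces an eta form $\eta$ on $B$ with
\begin{equation}\label{e:local}
d\eta=\int_{M/B}\widehat A(M/B)\,\ch(E)-\ch(\Ker\Ds),
\end{equation}
see \cite{Bi,BC1,BGV}. For fibres with boundary, Bismut and Cheeger \cite{BC2} proved an index theorem assuming that the boundary operators are invertible. Melrose and Piazza \cite{MP} replaced this assumption by the choice of a spectral section. Scott \cite{Sc} allowed any Grassmann section $\mathcal P$, and represented $\ch(\Ind\Ds_{\mathcal P})$ by a relative eta form which compares $\mathcal P$ with the Calder\'on projections.

In these works, jumps of the kernel are either excluded by hypothesis or removed by a perturbation of finite rank. Such a perturbation preserves the index bundle, but it gives no information on the kernels of the geometric operators themselves. For a generic family of abstract Fredholm operators the picture is classical \cite{Ko}: the kernel jumps along submanifolds of predictable codimension, and these represent characteristic classes of the index. The question is whether metrics, or connections, provide enough freedom for the same picture to hold. This is the Dirac operator case of Arnold's transversality hypothesis \cite{Arn,CdV}. We prove that they do, for all fibres of dimension at least three, all bases, and all eigenvalues.

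\subsection{Theorem (I): Petri's Condition}

From now on $B$ is a connected manifold without boundary. The fibres $X_b$ of $M\to B$ are compact and connected, of any dimension $n\ge3$, and the vertical tangent bundle is spin. It is convenient to use the $\Cl_n$-linear Dirac operator \cite[II.7]{LM}. It acts on the graded real bundle $\mathfrak S=P_{\rm Spin}\times_{{\rm Spin}(n)}\Cl_n$ and commutes with right multiplication by $\Cl_n$. We treat two cases together.
\begin{itemize}
\item[(m)] $D_b$ acts on $\mathfrak S$. The datum to be varied is the fibrewise metric.
\item[(c)] $D_b$ acts on $\mathfrak S\otimes_\R E$, and the fibrewise metric is arbitrary but fixed. The datum to be varied is the unitary connection on $E$ along the fibres.
\end{itemize}
If the fibres have boundary, we fix a smooth family of self-adjoint elliptic boundary conditions. These are to be preserved by the grading, by the right Clifford action and, in case (c), by the complex structure. The Grassmann sections of \cite{Sc} give examples.

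Fix a reference datum, and an open set $O\subset M$ which meets every fibre and whose closure avoids the boundary. Let $\Gg$ be the space of smooth data which agree with the reference datum outside $O$, with the $C^\infty$ topology. A property holds for \emph{generic} $p\in\Gg$ if it holds on a countable intersection of dense open sets. Such a set is dense.

Call an operator \emph{admissible} if it is odd, self-adjoint and $\Cl_n$-linear, and also complex linear in case (c). Thus $D_b$ is admissible. For a finite-dimensional graded $\Cl_n$-module $K$ with invariant inner product, complex in case (c), let $\Ss(K)$ be the real vector space of admissible endomorphisms of $K$. Let $\dot D$ denote the derivative of $D_b$ along a variation of the datum.

\medskip
\noindent{\bf Theorem (I)} {\it For generic $p\in\Gg$ the following holds at every $b\in B$. Let $A$ be an admissible operator of finite rank which commutes with $D_b$. If
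\begin{equation}\label{e:petri}
\Tr(\dot D A)=0
\end{equation}
for all variations of the datum supported in $O\cap X_b$, then $A=0$.}
\medskip

In other words, on any finite collection of eigenspaces, local geometric variations produce every first-order splitting that the Clifford symmetry allows. For the kernel alone this property is known as Petri's condition, and for a single eigenvalue as the strong Arnold hypothesis. Since $B$ is arbitrary, the theorem says that it fails only in infinite codimension.

\subsection{Theorem (II): Transversality}

Suppose that $\Lambda>0$ is not an eigenvalue of $D_b$. The spectral subspaces for $(-\Lambda,\Lambda)$ form a smooth bundle of graded modules near $b$. Trivialize this bundle, with fibre $K$. The restriction of $\Ds$ becomes a smooth map
\[
\Phi:\{\text{neighbourhood of }b\}\longrightarrow\Ss(K).
\]
It is well defined up to the action of the group $G_K$ of even isometric module automorphisms of $K$. A \emph{spectral condition} is a $G_K$-invariant submanifold $\Ww\subset\Ss(K)$. We say that $\Ds$ is \emph{transverse} to $\Ww$ if $\Phi$ is transverse to $\Ww$ at $b$, for all $b$ and $\Lambda$ whose spectral subspace is isomorphic to $K$.

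\medskip
\noindent{\bf Theorem (II)} {\it Given countably many spectral conditions, the family $\Ds$ defined by a generic $p\in\Gg$ is transverse to all of them.}
\medskip

We state the consequences in terms of the usual complex spinor Dirac operator. Let $r$ be the complex dimension of its kernel, and let $r_\pm$ be the dimensions of the chiral parts. In case (m) with $n\equiv2,\dots,6\pmod 8$, divide these numbers by two.

\begin{cor}\label{c:strata}
For generic $p$, the points of $B$ with a given value of $r$, and of $r_\pm$ if $n$ is even, form a submanifold, possibly empty. In case {\rm(c)} its codimension is $2r_+r_-$ for even $n$, and $r^2$ for odd $n$. In case {\rm(m)} its codimension is
\[
\begin{array}{c|cccc}
n \bmod 8&0&1&2&3\\ \hline
&r_+r_-&r(r-1)/2&r(r-1)&r(2r-1)\\[2mm]
n \bmod 8&4&5&6&7\\ \hline
&4r_+r_-&r(2r+1)&r(r+1)&r(r+1)/2
\end{array}
\]
Near each of its points $b$, with $K=\Ker D_b$, the map $\Phi$ is a submersion to $\Ss(K)$.

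Moreover, a non-zero eigenvalue of multiplicity $\nu$ over $\mathbb F$ occurs only on a countable union of submanifolds of codimension at least
\[
\nu-1+\tfrac12\nu(\nu-1)\dim_\R\mathbb F .
\]
Here $\mathbb F=\C$ in case {\rm(c)}. In case {\rm(m)}, $\mathbb F=\R$ for $n\equiv0,6,7$, $\mathbb F=\C$ for $n\equiv1,5$, and $\mathbb F=\mathbb H$ for $n\equiv2,3,4\pmod8$.
\end{cor}

This gives a range in which the hypothesis of \eqref{e:local} can be met geometrically. For closed fibres $X$ define a number $c$ as follows. In case (c), put $c=2|{\rm ind}\,D_b^+|+2$ for even $n$, and $c=1$ for odd $n$. In case (m), put
\[
\begin{array}{c|cccccccc}
n\bmod8&0&1&2&3&4&5&6&7\\ \hline
c&|\widehat A(X)|+1&1\text{ or }3&2\text{ or }6&1&2|\widehat A(X)|+4&3&2&1
\end{array}
\]
where the larger value is taken when $\alpha(X)\ne0$.

\begin{cor}\label{c:eta}
Let $B$ and the fibres be closed. If $\dim B<c$, then for an open dense set of $p\in\Gg$ every $\Ker D_b$ has the least dimension allowed by the index theorem. For these $p$ the kernels form a bundle and the eta form is defined.
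\end{cor}

Similarly, take case (c) with $n$ odd and $\dim B\le3$. Corollary \ref{c:strata} shows that generically only one simple eigenvalue crosses zero at a time, and that it does so transversally. This is the hypothesis under which Wittmann \cite{Wi} constructed an integrable eta form.

\subsection{The Chern Character of the Index Bundle}

For bases of any dimension, the jumping kernels recover the Chern character. Consider case (c) with $n$ even and $B$ closed and oriented. The fibres may have boundary. Let $m$ be the index of $D_b^+$; after interchanging the chiralities we may assume $m\ge0$. Put
\[
Z=\{(b,\ell):\ \ell\text{ is a complex line in }\Ker D_b^+\},\qquad \rho:Z\to B,
\]
and let $x$ be the first Chern class of the dual of the tautological line bundle.

\begin{cor}\label{c:chern}
For a generic connection, $Z$ is a closed oriented manifold of dimension $\dim B+2m-2$, possibly empty. In $H^{\bullet}(B;\mathbb Q)$,
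\begin{equation}\label{e:chern}
\sum_{i\ge1}(-1)^i(i-1)!\,\ch_i(\Ind\Ds)=\log\Big(1+\sum_{i\ge1}\rho_!\,x^{i+m-1}\Big).
\end{equation}
\end{cor}

For a Grassmann section, the classes on the left are those which \cite{Sc} represents by eta forms. The passage from transversality to \eqref{e:chern} is the classical computation with Segre classes. The new point is that it applies to geometric families.

\subsection{Relation to Earlier Work}

When $B$ is a point, the minimality of the kernel for generic metrics is a theorem of Ammann, Dahl and Humbert \cite{ADH1,ADH2}, proved by surgery. It followed work of Maier \cite{Ma} for $n\le4$ and of B\"ar and Dahl \cite{BD}. Generic connections were treated in low dimensions by Anghel \cite{An} and Maier \cite{Ma}. Dahl \cite{Da} proved generic simplicity of the eigenvalues for $n=3$.

For families of metrics, the strongest general position result we know is that of Ammann and Dahl \cite{AD}. They show that non-minimal metrics have codimension at least two when $n=2$ or $4$. For $n=4$ they announce the bound $|\widehat A(X)|+2$. Corollary \ref{c:eta} gives $2|\widehat A(X)|+4$, with codimension understood in terms of generic families.

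For the Laplace--Beltrami operator, Greilhuber and Kepplinger \cite{GK} proved that the strong Arnold hypothesis fails only in infinite codimension. Wendl \cite{We} proved the corresponding statement on Petri's condition for Cauchy--Riemann operators, and Doan and Walpuski \cite{DW} put his argument into a general framework. We borrow from Wendl the plan of showing that the linearization of the equation \eqref{e:petri} has very large rank.

For Dirac operators this plan does not work as it stands. On a flat $7$-torus with parallel spinors, the volume element gives a solution $A$ of \eqref{e:petri} at which the linearization vanishes. We therefore use a sequence of equations on the integral kernel of $A$ near the diagonal. Testing with rapidly oscillating variations shows that either one of these equations has a linearization of infinite rank, or the next equation holds too. The sequence climbs first through the Clifford degrees and then through the orders of vanishing, and unique continuation forces it to stop. The first step detects a $3$-form. For $n=3$ this is related to the second-order spectral asymmetry found by Downes, Levitin and Vassiliev \cite{DLV}.

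Flat tori show that the word ``generic'' is needed in Theorem (I). The hypothesis $n\ge3$ is needed as well. A hyperelliptic surface of genus $\gamma$ has a spin structure with $r=\lfloor(\gamma+1)/2\rfloor$ \cite{Hi}. A family of metrics which parameterizes a neighbourhood of this surface in Teichm\"uller space contains its conformal class, and so does every nearby family. Yet $r(r-1)>6\gamma-6$ for large $\gamma$.

\section{Preliminaries}

We identify $\Cl_n$ with the exterior algebra, with the convention $v^2=-|v|^2$ for vectors. The component of degree $d$ of $u$ is written $u^{(d)}$, and $\la\ ,\ \ra$ is extended complex bilinearly. An odd element of $\Cl_n$ is self-adjoint if and only if its degrees are $\equiv3\pmod4$. It is skew-adjoint if and only if its degrees are $\equiv1\pmod4$. For vectors $k,w,v$ with $k\perp w$, one checks on monomials that
\begin{align}
[kw,v]&=2\la k,v\ra w-2\la w,v\ra k,\label{e:comm}\\
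kw\,u+u\,kw&=2\,k\wedge w\wedge u+2\,\iota_k\iota_wu,\label{e:anti}\\
vu-uv&=2\,v\wedge u\qquad(u\text{ odd}).\label{e:wedge}
\end{align}
Brackets $[\ ,\ ]$ denote ordinary commutators, and $\{\ ,\ \}$ anticommutators. A $\Cl_n$-linear endomorphism of a fibre of our bundle is left multiplication by an element of $\Cl(T_xX)$, with coefficients in $\End E_x$ in case (c).

Given metrics $g_0$ and $g$, there is a unique positive $g_0$-symmetric map taking $g_0$-orthonormal frames to $g$-orthonormal frames. It identifies the spinor bundles. Multiplication by the square root of the ratio of the volume forms then identifies the $L^2$ spaces. For a variation $\dot g=-2h$, the Koszul formula gives, as in \cite{BG},
\begin{equation}\label{e:var}
\dot\nabla_v=-\tfrac12\sum_le_l\wedge(\nabla_{e_l}h)(v),\qquad
\dot D=\sum_le_l\nabla_{h(e_l)}+\tfrac12\dv h .
\end{equation}
Here $\nabla$ is the spin connection, $h$ is regarded as a symmetric endomorphism, and $\dv h=\sum_l(\nabla_{e_l}h)(e_l)$. In case (c), $\dot D$ is Clifford multiplication by the variation of the connection.

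Writing metrics as exponentials of symmetric endomorphisms, we regard $\Gg$ in both cases as a separable Fr\'echet space.

\medskip
Fix $(p_0,b_0)\in\Gg\times B$ and a number $\Lambda>0$ outside the spectrum of $D=D_{p_0,b_0}$. Trivialize the fibration and $E$ near $b_0$, with fibre $X$, and identify the $L^2$ spaces as above. For $(p,b)$ near $(p_0,b_0)$, let $P_{p,b}$ be the spectral projection for $(-\Lambda,\Lambda)$. It depends smoothly on $(p,b)$. By elliptic regularity, so does its integral kernel over the interior. Put $P=P_{p_0,b_0}$ and $K=\ran P$. The map
\[
U_{p,b}=P_{p,b}(PP_{p,b}P)^{-1/2}:K\longrightarrow\ran P_{p,b}
\]
is an even isometric isomorphism of modules. We set
\[
\Phi(p,b)=U_{p,b}^*D_{p,b}U_{p,b},\qquad A_{p,b}=U_{p,b}AU_{p,b}^*\quad(A\in\Ss(K)),
\]
and call this the \emph{chart} centred at $(p_0,b_0)$. At the centre $\dot U=\dot PP$ and $P\dot PP=0$. Hence, for variations of $p$,
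\begin{equation}\label{e:chart}
\dot\Phi=P\dot DP,\qquad \dot A=\dot PA+A\dot P .
\end{equation}

Let $A(x,y)$ be the integral kernel of $A\in\Ss(K)$. Define
\[
A_0(x)=A(x,x),\qquad A_1(v)=\tfrac12(\nabla^x_v-\nabla^y_v)A(x,y)\big|_{y=x}.
\]
On the diagonal we then have
\begin{equation}\label{e:xy}
\nabla_v^xA=A_1(v)+\tfrac12\nabla_vA_0,\qquad \nabla^y_vA=-A_1(v)+\tfrac12\nabla_vA_0 .
\end{equation}
Both $A_0$ and $A_1(v)$ are odd. Since $A(x,y)^*=A(y,x)$, the first is self-adjoint and the second is skew-adjoint. So in case (m), $A_0$ has only degrees $\equiv3$ and $A_1(v)$ only degrees $\equiv1\pmod 4$.

Fix a coordinate ball $O_0$ with closure in the interior of $X$. We consider the following countable list of conditions on $A$ over $O_0$.
\begin{itemize}
\item[$(T_d)$] $A_0^{(d)}=0$.
\item[$(S_d)$] $\iota_v\big(A_1(v)^{(d)}\big)=0$ for all tangent vectors $v$.
\item[$(V_j)$] All derivatives of $A(x,y)$ of order less than $j$ vanish on the diagonal.
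\end{itemize}
These conditions are unchanged when $A(x,y)$ is multiplied by $f(x)f(y)$ with $f>0$. They therefore do not depend on the identifications made above.

In a chart, each condition on $A_{p,b}$ takes the form $\Theta(p,b,A)=0$. Here $\Theta$ is a smooth map to a space of smooth vector-valued functions on $O_0$, obtained by taking components in orthonormal frames or in coordinates. We call a condition \emph{effective} at $(p_0,b_0,A)$ if it holds there and if, in the chart centred there, $d_p\Theta$ has infinite rank on the variations supported in $O_0$.

\begin{lem}\label{l:first}
If \eqref{e:petri} holds for all variations supported in $O_0$, then $A$ satisfies $(S_1)$ in case {\rm(m)} and $(T_1)$ in case {\rm(c)}.
\end{lem}

\begin{proof}
The trace of left multiplication by a Clifford element is a positive multiple of its scalar part. In case (m), $A_0$ has no component of degree one. By \eqref{e:var} and \eqref{e:xy}, $\Tr(\dot DA)$ is therefore a non-zero multiple of $\int\sum_l\la e_l,A_1(he_l)^{(1)}\ra$. As $h$ is an arbitrary symmetric tensor, $(S_1)$ follows. In case (c), $\Tr(\dot DA)$ is a non-zero multiple of the $L^2$ pairing of the variation with $A_0^{(1)}$. Both are $1$-forms with skew-Hermitian coefficients, so $A_0^{(1)}=0$.
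\end{proof}

We shall use Sard's theorem in the following form.

\begin{lem}\label{l:sard}
Let $T$ be a finite-dimensional manifold and $\Omega\subset\Gg\times T$ an open set. Let $F:\Omega\to\R^N$ be smooth, with $d_pF$ surjective everywhere. Then $0$ is a regular value of $F(p,\cdot)$ for generic $p$. In particular, if $N>\dim T$, then $F(p,\cdot)$ has no zeros for generic $p$.
\end{lem}

\begin{proof}
Cover $\Omega$ by countably many sets $\mathcal U\times C\subset\Omega$, with $\mathcal U$ open and $C$ a compact ball. Choose them so that, on each, the restriction of $d_pF$ to a fixed finite-dimensional subspace $H\subset\Gg$ is surjective. Consider the $p\in\mathcal U$ for which $F(p,\cdot)$ has a critical zero in $C$. They form a closed subset of $\mathcal U$. By finite-dimensional parametric transversality, this subset meets each translate of $H$ in a null set. It is therefore nowhere dense.
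\end{proof}

\section{Oscillating Variations}

We work at the centre of a chart. Put $\epsilon=1$ in case (m) and $\epsilon=0$ in case (c).

\subsection{Construction of the Variations}

Let $x_0\in O_0$, and let $k_0\perp w_0$ be real vectors at $x_0$ with $|k_0|=1$. Let $\phi$ be a linear function of the coordinates whose gradient $k$ equals $k_0$ at $x_0$. Choose a real vector field $w$, compactly supported in $O_0$, such that $w(x_0)=w_0$ and $w\perp k$ everywhere. For large $R$ consider the variation
\[
h=e^{iR\phi}\la w,\cdot\,\ra\,w\quad\text{in case (m)},\qquad
e^{iR\phi}\la w,\cdot\,\ra\otimes1_E\quad\text{in case (c)}.
\]
Each is a complex linear combination of two genuine variations. We extend all derivatives complex linearly, complexifying the bundle in case (m).

Since $w\phi=0$, formula \eqref{e:var} gives $\dot D=e^{iR\phi}W=We^{iR\phi}$, where $W$ is independent of $R$:
\[
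W=w\nabla_w+v_0\quad\text{in case (m)},\qquad W=w\quad\text{in case (c)}.
\]
Here $v_0$ is a vector field, acting by Clifford multiplication. Put $\kappa=(ik)^{-1}=ik/|k|^2$, and define differential operators by
\begin{equation}\label{e:L}
\begin{aligned}
L_1&=-\kappa W,&\qquad L_{q+1}&=-\kappa[D,L_q],\\
L_1'&=-W\kappa,&L'_{q+1}&=-[D,L'_q]\kappa .
\end{aligned}
\end{equation}
The operators $L_q$ and $L_q'$ have order at most $q-1+\epsilon$, and are supported in the support of $w$.

\begin{lem}\label{l:wkb}
Let $A\in\Ss(K)$. For every $\ell$ and all sufficiently large $N$,
\begin{equation}\label{e:wkb}
\dot A=\sum_{q=1}^NR^{-q}\big(e^{iR\phi}L_qA-AL'_qe^{iR\phi}\big)+O(R^{-\ell}).
\end{equation}
The error is measured in the $C^\ell$ norm of the integral kernel on $O_0\times O_0$.
\end{lem}

\begin{proof}
Put $Y=e^{iR\phi}\sum_{q\le N}R^{-q}L_q$ and $Y'=\sum_{q\le N}R^{-q}L'_qe^{iR\phi}$. We have $[D,e^{iR\phi}]=iRk\,e^{iR\phi}$. With \eqref{e:L}, the sums telescope:
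\[
[D,Y]=-\dot D+R^{-N}e^{iR\phi}[D,L_N],\qquad
[D,Y']=-\dot D+R^{-N}[D,L'_N]e^{iR\phi}.
\]
Let $\psi\in K$ with $D\psi=\lambda\psi$. Then $\dot P\psi$ is the unique solution orthogonal to $K$ of
\[
(D-\lambda)\dot P\psi=-(1-P)\dot D\psi .
\]
The section $Y\psi$ is supported in the interior, and $(D-\lambda)Y\psi=-\dot D\psi+O(R^{s-N})$ in each Sobolev space $H^s$. Since $d\phi\ne0$, integration by parts shows that $PY\psi$ and $P\dot D\psi$ are $O(R^{-\infty})$. The operator $D-\lambda$ is invertible on $K^\perp$. Together with interior elliptic estimates this gives $\dot P\psi-Y\psi=O(R^{s-N})$ in $H^s(O_0)$.

Thus $\dot PP$ agrees with $YP$ up to such errors. The same argument, applied to $-Y'^*$ and the conjugate variation, shows that $P\dot P$ agrees with $-PY'$. Now use \eqref{e:chart} and the Sobolev embedding theorem.
\end{proof}

We need the principal symbols of the first two pairs of operators at $x_0$. Replace $\partial/\partial x$ by a vector $\zeta$, so that $D$ has symbol $\zeta$ and $W$ has symbol $\la w,\zeta\ra^\epsilon w$. At $x_0$ we have $\kappa=ik$. From \eqref{e:L} and \eqref{e:comm} we find
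\begin{equation}\label{e:symbols}
\begin{aligned}
\sigma(L_1)&=-i\la w,\zeta\ra^\epsilon\,kw,&\quad
\sigma(L_2)&=\la w,\zeta\ra^\epsilon\big(2\la w,\zeta\ra+2\la k,\zeta\ra kw\big),\\
\sigma(L'_1)&=i\la w,\zeta\ra^\epsilon\,kw,&
\sigma(L'_2)&=\la w,\zeta\ra^\epsilon\big(-2\la w,\zeta\ra+2\la k,\zeta\ra kw\big).
\end{aligned}
\end{equation}
Indeed, apart from the factor $\la w,\zeta\ra^\epsilon$, the symbols on the right are $-k[\zeta,kw]$ and $[\zeta,kw]k$.

Oscillation detects infinite rank in the following way.

\begin{lem}\label{l:rank}
Let $\mathcal L$ be a linear map of finite rank from variations to continuous vector-valued functions on $O_0$. Suppose that on the variations above it takes the value $R^\gamma e^{iR\phi}(\sigma+O(R^{-1}))$, locally uniformly, with $\sigma$ continuous and independent of $R$. Then $\sigma=0$.
\end{lem}

\begin{proof}
After division by $R^\gamma$ these functions lie in a fixed finite-dimensional space. By the Riemann--Lebesgue lemma they tend to zero as distributions. Hence they tend to zero locally uniformly, while their pointwise norms tend to $|\sigma|$.
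\end{proof}

\subsection{An Algebraic Lemma}

The last step of the argument leads to the following equation. The sign of the constant is essential, and so is the hypothesis $n\ge3$.

\begin{lem}\label{l:alg}
Let $n\ge3$ and $\mu>0$. Let $a$ be a homogeneous polynomial on $\R^n$ with values in $\Cl_n\otimes_\R\End(\C^e)$. Suppose that
\begin{equation}\label{e:alg}
\big[(\partial_ka)(w),\,kw\big]=\mu\,a(w)
\end{equation}
for all unit vectors $k$ and all $w\perp k$. Then $a=0$.
\end{lem}

\begin{proof}
Suppose $a\ne0$, and put $Q(\xi)=\la\xi,\xi\ra$. We have $(\partial_kQ)(w)=0$ for $w\perp k$. So \eqref{e:alg} is preserved when $a$ is divided by a power of $Q$, and we may assume that $Q$ does not divide $a$. Being polynomial in $w$, equation \eqref{e:alg} also holds for complex $w\perp k$.

Since $Q$ is irreducible, $a$ is non-zero at some complex null vector. That vector lies in the complexification of a real three-dimensional subspace $V$. Let $\mathcal N$ be the null cone of $V\otimes\C$.

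Consider the restrictions to $\mathcal N$ of homogeneous polynomials of the same degree as $a$. Let $\mathcal H$ be the space of those which satisfy \eqref{e:alg} for unit $k\in V$ and $w\in\mathcal N$ with $w\perp k$. This makes sense because $k$ is then tangent to $\mathcal N$ at $w$. The space $\mathcal H$ is non-zero. It is a finite-dimensional complex representation of ${\rm Spin}(V)$ under
\[
(g\cdot f)(w)=g\,f(g^{-1}wg)\,g^{-1}.
\]

Take an orthonormal basis $k,e_1,e_2$ of $V$ and put $z=(e_1+ie_2)/\sqrt2$. The element $kz$ is nilpotent in the complexified Lie algebra $\mathfrak{sl}_2(\C)$, so it annihilates some non-zero $f\in\mathcal H$. This means that
\[
[kz,f(w)]=(\partial_{[kz,w]}f)(w)\qquad(w\in\mathcal N).
\]
Put $u=f(\bar z)$. By \eqref{e:comm}, $[kz,\bar z]=-2k$, and so $[kz,u]=-2(\partial_kf)(\bar z)$. Substituting this into \eqref{e:alg} at $w=\bar z$ gives
\[
\ad(k\bar z)\ad(kz)\,u=2\mu\,u .
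\]
The commutator with a real bivector is a skew-adjoint operator. Hence $\ad(k\bar z)=-\ad(kz)^*$, and the operator on the left is negative semidefinite. Therefore $u=0$.

Since $f$ is invariant under $\exp(t\,kz)$, it vanishes at all the vectors
\[
\exp(t\ad(kz))\,\bar z=\bar z-2tk-2t^2z,\qquad t\in\C .
\]
These span every line of $\mathcal N$ except $\C z$. So $f=0$, a contradiction.
\end{proof}

\section{Petri's Condition}

\subsection{Existence of an Effective Condition}

\begin{prop}\label{p:main}
Let $A\in\Ss(K)$ be non-zero and commute with $D$. Suppose that \eqref{e:petri} holds for all variations supported in $O_0$. Then one of the conditions $(T_d)$, $(S_d)$, $(V_j)$ is effective at $A$.
\end{prop}

\begin{proof}
Assume that none is effective. Then Lemma \ref{l:rank} applies to the linearization of every condition that $A$ satisfies. The point $x_0$ and the vectors $k_0\perp w_0$ are at our disposal. When evaluating at $x_0$ we write $k,w$ for $k_0,w_0$.

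\medskip
\emph{Step 1: in case {\rm(c)}, $A$ satisfies $(V_1)$.}
By Lemma \ref{l:first}, $(T_1)$ holds. Let $d$ be odd, and suppose that $(T_{d'})$ holds for all odd $d'\le d$. By \eqref{e:wkb} and \eqref{e:symbols},
\[
\dot A_0=R^{-1}e^{iR\phi}\big(\sigma+O(R^{-1})\big),\qquad\sigma(x_0)=-i\{kw,A_0\}.
\]
Lemma \ref{l:rank}, applied to $(T_d)$, shows that the component of degree $d$ of $\sigma(x_0)$ is zero. As $A_0^{(d-2)}=0$, formula \eqref{e:anti} gives $\iota_k\iota_wA_0^{(d+2)}=0$ for all orthonormal $k,w$. Hence $(T_{d+2})$ holds. By induction $A_0=0$ on $O_0$.

\medskip
\emph{Step 2: in case {\rm(m)}, $A$ satisfies $(V_2)$.}
By Lemma \ref{l:first}, $(S_1)$ holds. We prove in turn $(T_3),(S_5),(T_7),(S_9),\dots$, assuming at each stage all the preceding conditions.

Suppose that we have reached $(S_d)$, with $d\equiv1\pmod4$. The variation of $A_1(v)$ has three parts. The variation of the frame contributes $O(1)$. The first derivatives of $\dot A$ are also $O(1)$, by \eqref{e:wkb}. The variation of the spin connection contributes $\frac12\{\dot\nabla_v,A_0\}$. By \eqref{e:var} the total is
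\[
-\tfrac i4R\,e^{iR\phi}\la w,v\ra\{kw,A_0\}+O(1).
\]
Apply Lemma \ref{l:rank} to $(S_d)$, and use \eqref{e:anti} together with $A_0^{(d-2)}=0$. We obtain
\[
\la w,v\ra\,\iota_v\iota_k\iota_wA_0^{(d+2)}=0
\]
for all $v$ and all orthonormal $k,w$. Since $d+2\ge3$, this implies $(T_{d+2})$.

Suppose next that we have reached $(T_d)$, with $d\equiv3\pmod4$. By \eqref{e:wkb},
\[
\dot A_0=R^{-1}e^{iR\phi}\big(\sigma+O(R^{-1})\big),
\]
where $\sigma$ is the restriction to the diagonal of the kernel of $L_1A-AL_1'$. The kernel of $A\circ\nabla_w$ is $-\nabla^y_wA-(\dv w)(y)A$. Hence \eqref{e:L} and \eqref{e:xy} give
\[
\sigma(x_0)=-i\{kw,A_1(w)\}+\sigma' .
\]
Here $\sigma'$ is a sum of products of $A_0$ or $\nabla_wA_0$ with even Clifford elements of degree at most two. The component of degree $d$ of $\sigma'$ involves only $A_0^{(d)}$ and $A_0^{(d\pm2)}$. The former vanishes by $(T_d)$, and the latter vanish because $d\pm2\equiv1\pmod4$. So Lemma \ref{l:rank} and \eqref{e:anti} give
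\[
k\wedge w\wedge A_1(w)^{(d-2)}+\iota_k\iota_wA_1(w)^{(d+2)}=0 .
\]
The first term is divisible by $k$ and the second is annihilated by $\iota_k$, so both vanish. Thus the form $\iota_wA_1(w)^{(d+2)}$ is annihilated by $\iota_k$ for every $k\perp w$, and also by $\iota_w$. It has positive degree, so it is zero. This is $(S_{d+2})$.

We now know that $A_0=0$ and $\iota_vA_1(v)=0$ on $O_0$. Restrict the kernel of the identity $DA=AD$ to the diagonal. By \eqref{e:xy} this gives $\sum_le_lA_1(e_l)=\sum_lA_1(e_l)e_l$. By \eqref{e:wedge},
\[
\sum_le_l\wedge A_1(e_l)=0 .
\]
Contract with $v$, and use the polarized identity $\iota_vA_1(e_l)=-\iota_{e_l}A_1(v)$. The result is
\[
0=A_1(v)+\sum_le_l\wedge\iota_{e_l}A_1(v)=\sum_d(1+d)\,A_1(v)^{(d)} .
\]
So $A_1=0$, and $(V_2)$ follows from \eqref{e:xy}.

\medskip
\emph{Step 3: the order of vanishing is finite.}
Aronszajn's theorem \cite{Aro} applies to $D^2-\lambda^2$, which has smooth coefficients and scalar principal symbol. It says that a solution on a connected manifold which vanishes to infinite order at an interior point is zero. The same conclusion holds for any $\psi\in K$, because each eigencomponent of $\psi$ is a polynomial in $D$ applied to $\psi$.

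Suppose that every $(V_j)$ held. Then $A(\cdot,y)=0$ for all $y\in O_0$, and so $A(y,\cdot)=0$ by self-adjointness. Every element of $\ran A$ would vanish on $O_0$, and hence everywhere. This contradicts $A\ne0$. There is therefore a largest $j$ for which $(V_j)$ holds. By Steps 1 and 2, $j\ge1+\epsilon$.

\medskip
\emph{Step 4: the leading Taylor coefficient vanishes.}
Choose $x_0\in O_0$ at which some derivative of $A(x,y)$ of order $j$ is non-zero. Make the coordinates orthonormal at $x_0$ by a linear change, and trivialize the bundle by orthonormal frames. Since $A$ vanishes to order $j$ all along the diagonal,
\[
A(x,y)=a(x-y)+O\big((|x-x_0|+|y-x_0|)^{j+1}\big),
\]
where $a\ne0$ is a homogeneous polynomial of degree $j$.

Let $\partial_{w_0}$ be the constant coordinate vector field, acting in the variable $x$. The function
\[
\partial_{w_0}^{\,j-1-\epsilon}A(x,y)\big|_{y=x}
\]
is one of those whose vanishing is required by $(V_j)$. We compute its variation from \eqref{e:wkb}. As $\phi$ is linear and $\partial_{w_0}\phi=0$, no derivative falls on a phase factor.

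The term $q=1$ contains at most $j-1$ derivatives of $A$, so it vanishes on the diagonal. The terms with $q\ge3$ are $O(R^{-3})$. The term $q=2$ contains at most $j$ derivatives of $A$, so only the principal symbols of $L_2$ and $L_2'$ contribute to it. Composition with $\partial/\partial x$, on either side of $A$, differentiates $a$. By \eqref{e:symbols} the variation is therefore $R^{-2}e^{iR\phi}(\sigma+O(R^{-1}))$, with
\[
\sigma(x_0)=\partial_w^{\,j-1}\big(4\,\partial_wa+2\,[kw,\partial_ka]\big)
=4\,j!\,a(w)+2\,(j-1)!\,\big[kw,(\partial_ka)(w)\big].
\]
Lemma \ref{l:rank}, applied to $(V_j)$, gives $\sigma(x_0)=0$. This is equation \eqref{e:alg} with $\mu=2j$. By Lemma \ref{l:alg}, $a=0$, which is a contradiction.
\end{proof}

\subsection{Proof of Theorem (I)}

Cover $B$ by countably many open sets $B_0$, each with a trivialization of the fibration and a ball $O_0\subset X$ such that $B_0\times\overline{O_0}\subset O$. Any variation on a fibre over $B_0$ which is supported in $O_0$ extends to a variation in $\Gg$, by means of a cut-off function on $B_0$.

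Fix such a $B_0$, a rational number $\Lambda>0$, and one condition from our list. Over the open set of $(p,b)\in\Gg\times B_0$ where $\Lambda$ is not an eigenvalue, the spaces $\Ss(\ran P_{p,b})$ form a vector bundle of locally finite rank. Its total space is second countable. Let $\Zz$ be the set of points $(p,b,A)$ of the total space at which the chosen condition is effective.

Take a point of $\Zz$, and use the chart centred there to identify the total space locally with $\Gg\times T$, where $T=B_0\times\Ss(K)$. Choose $N>\dim T$. Since $d_p\Theta$ has infinite rank, we can compose $\Theta$ with $N$ continuous linear functionals to obtain a map $F$ to $\R^N$ with $d_pF$ surjective at the point. Then $d_pF$ is surjective on a neighbourhood $\Omega$, and $F$ vanishes on $\Zz\cap\Omega$. By Lemma \ref{l:sard}, a generic $p$ does not lie in the projection of $\Zz\cap\Omega$ to $\Gg$.

Countably many such neighbourhoods cover $\Zz$. There are also only countably many choices of $B_0$, of $\Lambda$ and of the condition. Thus, for generic $p$, no condition is effective at any $b$ and $A$.

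Now let $A$ be as in Theorem (I) for such a $p$. It has finite rank and commutes with $D_b$, so it belongs to $\Ss(\ran P_{p,b})$ for some rational $\Lambda$ outside the spectrum. By Proposition \ref{p:main}, $A=0$. \qed

\section{Transversality and the Chern Character}

\subsection{Proof of Theorem (II)}

It is enough to treat one spectral condition $\Ww\subset\Ss(K)$. The spectral projection is locally constant in $\Lambda$, so it is also enough to treat one rational $\Lambda$.

Let $\mathcal Y$ be the set of pairs $(p,b)$ with the following properties: the conclusion of Theorem (I) holds, $\Lambda$ is not an eigenvalue, $\ran P_{p,b}\cong K$, and the restriction of $D_{p,b}$ corresponds to a point of $\Ww$. Use the chart centred at a point of $\mathcal Y$, and let $\Phi_0\in\Ww$ be the value of $\Phi$ there.

Suppose that $A\in\Ss(K)$ is orthogonal both to $T_{\Phi_0}\Ww$ and to the image of $d_p\Phi$. Since $\Ww$ is invariant, $\Tr(A[\xi,\Phi_0])=0$ for every $\xi$ in the Lie algebra of $G_K$. The commutator $[\Phi_0,A]$ is itself in this Lie algebra, so it is zero. By \eqref{e:chart}, $A$ also satisfies \eqref{e:petri}. Hence $A=0$.

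Let $f$ be a local submersion which defines $\Ww$ near $\Phi_0$. We have shown that $F=f\circ\Phi$ has $d_pF$ surjective near the chosen point. By Lemma \ref{l:sard} with $T=B$, for generic $p$ the map $\Phi(p,\cdot)$ is transverse to $\Ww$ throughout that neighbourhood. Countably many such neighbourhoods cover $\mathcal Y$. Together with Theorem (I), this proves the assertion. \qed

\subsection{Proof of Corollaries \ref{c:strata} and \ref{c:eta}}

Apply Theorem (II) to $\Ww=\{0\}\subset\Ss(K)$, for each of the countably many isomorphism classes of modules $K$. At a point $b$, take $\Lambda$ smaller than the first positive eigenvalue. Then $K=\Ker D_b$, and $\Phi$ is a submersion at $b$. The nearby points with the same kernel dimension form the set $\Phi^{-1}(0)$, which has codimension $\dim\Ss(K)$.

The space $\Ss(K)$ is read off from the classification of Clifford modules \cite[I.4--5]{LM}. In case (c), it consists of the complex $r_+\times r_-$ matrices for even $n$, and of the Hermitian $r\times r$ matrices for odd $n$. In case (m), $K$ is a sum of $r$ irreducible graded modules. For $n\equiv0,1,\dots,7\pmod8$, the space $\Ss(K)$ consists respectively of the following matrices:
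\begin{center}
real $r_+\times r_-$, \ real skew, \ complex skew, \ quaternionic Hermitian,\\
quaternionic $r_+\times r_-$, \ quaternionic skew-Hermitian, \ complex symmetric, \ real symmetric.
\end{center}
Their dimensions are those listed.

For non-zero eigenvalues, prescribe the isomorphism types of the kernel and of the successive positive eigenspaces of an element of $\Ss(K)$. This defines a spectral condition, and there are countably many of these. Its codimension is a sum of non-negative terms. The kernel contributes the dimension just computed. Each positive eigenspace contributes one less than the dimension of its space of self-adjoint module endomorphisms. An eigenvalue of multiplicity $\nu$ over $\mathbb F$ gives a copy of the Hermitian $\nu\times\nu$ matrices over $\mathbb F$ inside such a space. Theorem (II) now gives the last assertion of Corollary \ref{c:strata}.

For closed fibres the index theorem prescribes $r_+-r_-$ in case (c) with $n$ even, and in case (m) with $4\mid n$. In case (m) with $n\equiv1,2\pmod8$ it prescribes the parity of $r$. There are no other constraints from the index. Substituting the smallest non-minimal values into Corollary \ref{c:strata} gives the number $c$. Hence, if $\dim B<c$, all kernels are minimal for generic $p$. For compact $B$ this property is open, since the kernel dimension is upper semicontinuous. This proves Corollary \ref{c:eta}. \qed

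\subsection{Proof of Corollary \ref{c:chern}}

Since $B$ is compact, there is a smooth finite-rank subbundle $F^-$ of the target of $\Ds^+$ which is transverse to the range of every $D_b^+$. Put $F^+=(\Ds^+)^{-1}F^-$. Let $e$ and $f$ be the ranks of $F^+$ and $F^-$, so that $e-f=m$, and enlarge $F^-$ if necessary so that $e\ge1$. Then $\Ind\Ds=[F^+]-[F^-]$. The restriction $L:F^+\to F^-$ has the same kernels and cokernels as $\Ds^+$, and the same derivative
\[
T_bB\longrightarrow\Hom(\Ker D_b^+,{\rm Coker}\,D_b^+).
\]
By Corollary \ref{c:strata}, this derivative is surjective for a generic connection.

On the bundle $\pi:\mathbb P(F^+)\to B$ of lines, $L$ defines a section of $\mathcal O(1)\otimes F^-$ whose zero set is $Z$. At $(b,\ell)\in Z$, variations of $\ell$ cover $\Hom(\ell,\ran L_b)$, and variations of $b$ cover $\Hom(\ell,{\rm Coker}\,L_b)$. So the section is transverse to zero. Therefore $Z$ is a closed oriented manifold of dimension $\dim B+2(e-1)-2f$, Poincar\'e dual to $\sum_sc_s(F^-)x^{f-s}$.

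The projective bundle formula reads $\pi_!\,x^{e-1+t}=c_t(-F^+)$, where the right side is zero for $t<0$. For $i\ge1$ it gives
\[
\rho_!\,x^{i+m-1}=\sum_sc_s(F^-)\,c_{i-s}(-F^+)=c_i(-\Ind\Ds).
\]
Finally, every $K$-theory class $\xi$ satisfies $\log c(\xi)=\sum_{i\ge1}(-1)^{i-1}(i-1)!\,\ch_i(\xi)$. Taking $\xi=-\Ind\Ds$ yields \eqref{e:chern}. \qed

\end{document}
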